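\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
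\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}

\title{Dynamics of gravitating vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of gravitating vortices on the sphere governs the slow motion of self-gravitating cosmic strings. Our first result is that every solution of the Einstein--Bogomol'nyi equations with GIT stable divisor is linearly stable, up to a drift of its moduli, for the four-dimensional Einstein--Maxwell--Higgs equations. Our main result justifies Manton's moduli space approximation for these equations, without symmetry assumptions. The limit is two-dimensional dilaton gravity coupled to a wave map into the moduli space, and each of its non-degenerate solutions is realized by a stable family of spatially closed spacetimes. As an application, we construct smooth solutions of the Einstein equations in which two cosmic strings collide and reconnect. The linearized operator is symmetric for an indefinite form, and the key step is to conjugate it to a non-negative operator in a way that is compatible with quasilinear estimates.
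\end{abstract}

\maketitle

\setlength{\parskip}{5pt}
\setlength{\parindent}{0pt}

\section{Introduction}

Let $\Sigma$ be a compact Riemann surface, and let $\phi$ be a holomorphic section of a line bundle $L$ of degree $N$. A \emph{gravitating vortex} \cite{AGG} consists of a K\"ahler form $\omega$ and a Hermitian metric $H$ on $L$ such that
\begin{equation}\label{eq:GV}
\begin{split}
i\Lambda_\omega F_H+\tfrac12(|\phi|_H^2-\tau)&=0,\\
S_\omega+\alpha(\Delta_\omega+\tau)(|\phi|_H^2-\tau)&=c,
\end{split}
\end{equation}
where $\alpha,\tau>0$ and $c$ are constants. The subject originates in the case $c=0$, which forces $\Sigma=\PP^1$ and $\alpha\tau N=1$. Then \eqref{eq:GV} are the \emph{Einstein--Bogomol'nyi equations} of Linet and Comtet--Gibbons \cite{Linet,CG}. For each solution, the product $\RR^{1,1}\times\Sigma$ solves the Einstein--Maxwell--Higgs equations of general relativity. The zeros of $\phi$ sweep out $N$ parallel cosmic strings, whose weight closes up the transverse space.

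The static theory is well understood. Building on work of Yang \cite{Yang}, Garcia-Fernandez, Pingali and Yao \cite{GPY} constructed a solution for every GIT polystable divisor and every area $V>4\pi N/\tau$. Uniqueness in the stable case was proved in \cite{AGGPY}. The solutions with stable divisor therefore form a moduli space
\[
\cM=\Big(\frac{4\pi N}{\tau},\infty\Big)\times (S^N\PP^1)^{s}/\operatorname{SL}(2,\CC).
\]
These results do not say whether the strings survive a perturbation, nor how they move. The physical interest of $\cM$ is stressed in \cite[\S1]{GPY}, and \cite[\S1]{AGGPY} proposes to use it to study string dynamics by the \emph{moduli space approximation}. This is Manton's principle \cite{Manton} that slowly moving solitons stay close to static ones and follow geodesics of their moduli space.

Without gravity, the principle was justified for vortices by Stuart \cite{Stuart} and Palvelev \cite{Palvelev}. Geevechi and Jerrard \cite{GJ} recently treated curved strings in Minkowski space, where geodesics are replaced by wave maps, and applied this to reconnection. In general relativity the approximation has been used formally, for black holes \cite{FE} and for strings \cite{Aldrovandi}; see also \cite{BRSU} for strings with compact cross-section. We know of no rigorous justification for solitons which gravitate. Gravity brings two obstacles. The kinetic energy is indefinite, so the Bogomol'nyi bound does not give a coercive conserved quantity. In addition, the initial data must satisfy constraints, which degenerate at the static solutions.

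The goal of this paper is to justify the approximation for the Einstein--Bogomol'nyi strings. Our first result concerns the linearized equations.

\begin{theorem}\label{th:linear}
Consider a solution of the Einstein--Bogomol'nyi equations with stable divisor, and the static spacetime $\RR\times S^1\times\Sigma$ that it defines, for a circle of any length. Every smooth solution of the linearized Einstein--Maxwell--Higgs equations is the sum of a pure gauge term, a term which is bounded for all time together with its derivatives, and a term $t\,w$, where $w$ is tangent to the family of product solutions.
\end{theorem}

To state the main result, let $\kappa=4\alpha$, and let $G$ be the $L^2$ metric on $\cM$ defined in Section \ref{subsec:moduli}. We allow a perturbation $\eps^2\Upsilon(|\phi|^2)$ of the Higgs potential, such as a small cosmological constant or a small departure from critical coupling. It induces a function $\cU=V^{-1/2}\int_\Sigma\Upsilon(|\phi|^2)$ on $\cM$. Let $\cW=I\times S^1$, where $I\ni0$ is a compact interval. For a Lorentzian metric $\gamma$ on $\cW$ and a map $m\colon\cW\to\cM$, the \emph{effective equations} are
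\begin{equation}\label{eq:eff}
\begin{split}
(\Box_\gamma V)\gamma-\nabla dV&=\kappa\big(m^*G-(\tfrac12|dm|^2+\cU)\gamma\big),\\
\nabla^a\partial_am+\frac{R_\gamma}{2\kappa}\grad V&=\grad\cU .
\end{split}
\end{equation}
They describe dilaton gravity coupled to a wave map, and the dilaton is the area $V$. To $(\gamma,m)$ we attach an explicit configuration $U^0_\eps$ on $\cW\times S^2$. It restricts to the gravitating vortex $m(x)$ over each $x\in\cW$, and its length and duration are of order $1/\eps$.

\begin{theorem}\label{th:mainintro}
Let $(\gamma,m)$ be non-degenerate in the sense of Definition \ref{def:nondeg}; for instance, let $m$ be an immersion along $t=0$. Then $(\gamma,m)$ solves \eqref{eq:eff} if and only if, for small $\eps$, there are smooth solutions of the Einstein--Maxwell--Higgs equations on $\cW\times S^2$ of the form
\[
U_\eps=U^0_\eps+O(\eps^2).
\]
These solutions are stable: initial data at distance $\delta\leqslant\eps^5$ from those of $U_\eps$, with no symmetry, generate a solution on all of $\cW\times S^2$ at distance $O(\delta/\eps)$ from $U_\eps$.
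\end{theorem}

The norms are specified in Theorem \ref{th:main}. No smallness is required of $(\gamma,m)$, so the strings travel distances comparable to the size of $\Sigma$, and the geometry changes by a definite amount. For odd $N$ and $\Upsilon=0$, arbitrarily large data for \eqref{eq:eff} with $V=V_1+t$ give solutions along which $V$ sweeps out the whole interval $(4\pi N/\tau,\infty)$; see Proposition \ref{prop:areal}. The existence theorem of \cite{GPY} for all areas is essential here, because the area evolves.

Since $\cM$ contains divisors with multiple points, Theorem \ref{th:mainintro} remains valid through collisions. This gives our third result.

\begin{theorem}\label{th:reconnect}
Let $N\geqslant5$ and $\Upsilon=0$. There are smooth solutions of the Einstein--Maxwell--Higgs equations on $I\times S^1\times S^2$ in which two strings reconnect. More precisely, the zero set of $\phi$ is a smooth surface on which time has exactly one critical point, a non-degenerate saddle. Its time slices consist of $N$ disjoint circles before the saddle and of $N-1$ after it. The same holds for all sufficiently close initial data.
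\end{theorem}

The proof of Theorem \ref{th:mainintro} follows the classical scheme of an approximate solution of high order and an energy estimate. In a suitable wave gauge, the linearized equations read $\Box v=\cL v$ for an elliptic operator $\cL$ on $\Sigma$. This operator is symmetric for the indefinite DeWitt form, which does not exclude complex eigenvalues or Jordan blocks. In Section \ref{sec:linear} we conjugate it to a non-negative self-adjoint operator by an explicit pseudodifferential operator $\cT$ on $\Sigma$. In Section \ref{sec:approx} we derive \eqref{eq:eff} and solve the field equations to all orders in $\eps$. There, non-degeneracy allows us to remove the obstructions to the constraints by changing the velocities of the moduli. The operator $\cT$ cannot be applied directly to the quasilinear equations, since it does not smooth along the strings and its commutators lose a derivative. In Section \ref{sec:estimates} we turn it off for waves travelling at an angle less than $\eps$ to the strings, which is exactly the range where it is not needed. Theorem \ref{th:reconnect} is proved in Section \ref{sec:reconnect}.

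Our results hold for times of order $1/\eps$, and we have not optimized the exponent $5$. They do not cover strictly polystable divisors, where there is an extra massless gauge field, or non-compact cross-sections, where $\cL$ has no spectral gap.

\section{The Einstein--Maxwell--Higgs equations and the moduli space}

In this section we fix our conventions, define the metric on $\cM$, and give the precise form of the main result. Throughout, $N\geqslant3$, $\kappa=4/(\tau N)$, and $L$ is a Hermitian line bundle of degree $N$ pulled back from $S^2$.

\subsection{The field equations}

A \emph{configuration} $U=(g,A,\phi)$ consists of a metric of signature $(-+++)$, a unitary connection $D=d-iA$ with curvature $F=dA$, and a section of $L$. We write $\langle\cdot,\cdot\rangle$ for the real inner product on $L$, and $W=\frac12(\tau-|\phi|^2)$. For a fixed smooth function $\Upsilon$, the action is
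\[
\cS(U)=\int\Big(\frac{R}{2\kappa}-\frac14F_{\mu\nu}F^{\mu\nu}-\frac12|D\phi|^2-\frac12W^2-\eps^2\Upsilon(|\phi|^2)\Big)\vol_g .
\]
On variations $v=(h,\sa,\psi)$ of $U$, and on gauge parameters $\zeta=(\xi,\lambda)$ formed by a vector field and a function, we use the indefinite forms
\[
(v,v)=\frac1{4\kappa}\Big(h_{\mu\nu}h^{\mu\nu}-\frac12(\tr h)^2\Big)+\sa_\mu\sa^\mu+|\psi|^2,
\qquad(\zeta,\zeta)=\frac{1}{2\kappa}\xi_\mu\xi^\mu+\lambda^2 .
\]
The \emph{Einstein--Maxwell--Higgs equations} are $\cE(U)=0$, where $\delta\cS=\int(\cE(U),v)\vol_g$. The three components of $\cE$ are
\begin{equation}\label{eq:EMH}
\begin{split}
&-2\Ric_{\mu\nu}+2\kappa\Big(\langle D_\mu\phi,D_\nu\phi\rangle+F_{\mu\rho}F_\nu{}^\rho+\big(\tfrac12W^2+\eps^2\Upsilon-\tfrac14F_{\rho\sigma}F^{\rho\sigma}\big)g_{\mu\nu}\Big),\\
&\nabla^\mu F_{\mu\nu}+\langle i\phi,D_\nu\phi\rangle,\qquad\qquad D^\mu D_\mu\phi+(W-2\eps^2\Upsilon')\phi .
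\end{split}
\end{equation}
The infinitesimal gauge action $P=P_U$ and its formal adjoint are
\begin{align*}
P\zeta&=(\Lie_\xi g,\ \iota_\xi F+d\lambda,\ D_\xi\phi+i\lambda\phi),\\
P^*v&=\big(-\nabla^\mu h_{\mu\nu}+\tfrac12\nabla_\nu\tr h+2\kappa(F_{\nu\rho}\sa^\rho+\langle D_\nu\phi,\psi\rangle),\ -\nabla^\mu\sa_\mu+\langle i\phi,\psi\rangle\big).
\end{align*}
Gauge invariance gives $P_U^*\cE(U)=0$ for every $U$.

\subsection{The moduli space}\label{subsec:moduli}

Let $q=(g_\Sigma,A,\phi)$ be a triple on $S^2$, with Gauss curvature $K$ and $B=*F$. In an oriented orthonormal frame, the equations \eqref{eq:GV} with $c=0$ read (cf.\ \cite[Proposition 4.2]{GPY})
\begin{equation}\label{eq:EB}
(D_1+iD_2)\phi=0,\qquad B=W,\qquad K=\kappa\big(\tfrac12|D\phi|^2+W^2\big).
\end{equation}
They imply that the product of $q$ with Minkowski space $(\RR^{1,1},\eta)$ solves \eqref{eq:EMH} for $\eps=0$. Recall that a divisor on $\PP^1$ is \emph{stable} if all its multiplicities are less than $N/2$.

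\begin{theorem}[{\cite[Theorem 1.1]{GPY}, \cite[Theorem 1.1]{AGGPY}}]\label{th:static}
For every $V>4\pi N/\tau$ and every $\mathsf s\in H^0(\PP^1,\mathcal O(N))$ with stable divisor, the equations \eqref{eq:GV} with $c=0$ and section $\mathsf s$ have a unique solution of area $V$.
\end{theorem}

The linearization of \eqref{eq:GV} at such a solution is invertible, modulo constant K\"ahler potentials \cite[proof of Lemma 3.1]{GPY}. Hence the solution depends smoothly on $(V,\mathsf s)$. Passing to a unitary frame, we obtain a smooth family $q(V,\mathsf s)$ of solutions of \eqref{eq:EB}, whose metrics are all conformal to the round one. The orbifold $\cM$ is the quotient of the space of pairs $(V,\mathsf s)$ by $\GL(2,\CC)$. Smooth maps into $\cM$ will always be given by smooth lifts to this space.

We use indices $a,b\in\{0,1\}$ on $\RR^{1,1}$, called \emph{horizontal}, and $i,j$ on $\Sigma$, called \emph{vertical}. A variation of the product splits as $v=(k,\beta,\varrho,\Psi)$, where
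\[
k_{ab}=h_{ab},\qquad\beta_a=(h_a{}^i,\sa_a),\qquad\varrho=\tfrac12g^{ij}h_{ij},\qquad\Psi=(h_{ij}-\varrho g_{ij},\sa_i,\psi).
\]
These components take values in a bundle $\VV\to\Sigma$. Each $\beta_a$ is a vertical gauge parameter. Writing $k=k^\circ+p\eta$ with $k^\circ$ trace-free, we have
\begin{equation}\label{eq:split}
(v,v)=\frac1{4\kappa}k^\circ_{ab}k^{\circ ab}+\eta^{ab}(\beta_a,\beta_b)-\frac{1}{\kappa}p\varrho+|\Psi|^2,
\end{equation}
where $|\Psi|^2$ is positive definite. For a vertical gauge parameter $\zeta$ on $\Sigma$, the only components of $P\zeta$ are $\varrho=\Div\xi$ and $\Psi=:P_0\zeta$.

\begin{lemma}\label{lem:ghost}
If the divisor is stable, the elliptic operator $P_0^*P_0$ is invertible.
\end{lemma}

\begin{proof}
If $P_0\zeta=0$, then $\xi$ is holomorphic and $D_\xi\phi=-i\lambda\phi$. Since $D\phi/\phi$ has a simple pole at each zero of $\phi$, the field $\xi$ vanishes at three or more points. Thus $\xi=0$, and then $\lambda=0$.
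\end{proof}

For a tangent vector $\dot q$ to the family $q(V,\mathsf s)$, we define
\begin{equation}\label{eq:bracket}
\zeta(\dot q)=(P_0^*P_0)^{-1}P_0^*\Psi(\dot q),\qquad[\dot q]=\dot q-P\zeta(\dot q),\qquad G(\dot q,\dot q)=\int_\Sigma|\Psi([\dot q])|^2 .
\end{equation}
By Proposition \ref{prop:kernel} below, $G$ is a Riemannian metric on $\cM$.

\subsection{Main result}

Let $x=(t,z)$ be coordinates on $\cW$, with $z\in\RR/\mathbb Z$, and let $y$ be coordinates on $S^2$. Consider a metric $\gamma=e^{2\vartheta}(-dt^2+dz^2)$ and a smooth map $m\colon\cW\to\cM$, with associated family $q(x)$. Put $(\xi_a,\lambda_a)=\zeta(\partial_aq)$ and $e_a=\partial_a-\xi_a$. The configuration $U^0_\eps$ on $\cW\times S^2$ restricts to $q(x)$ on each fibre, and has
\begin{equation}\label{eq:ansatz}
g=\eps^{-2}V^{-1/2}\gamma+g_{ij}(dy^i+\xi^i_adx^a)(dy^j+\xi^j_bdx^b),\qquad D_{\partial_a}=\partial_a-i\lambda_a .
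\end{equation}
This is the usual Kaluza--Klein ansatz with compensating fields (cf.\ \cite{DT}). It is chosen so that, on each fibre,
\begin{equation}\label{eq:velocity}
(h_a,\sa_a,\psi_a):=(\Lie_{e_a}g_\Sigma,\ \iota_{e_a}F,\ D_{e_a}\phi)=[\partial_aq].
\end{equation}
Let $\Omega=V^{-1/4}e^{\vartheta}$. We always take horizontal components in the orthonormal frame $\eps\Omega^{-1}e_a$. Variations of $U^0_\eps$ then become sections of $\VV$ over $\cW\times S^2$.

The norm $C^k$ refers to derivatives in $(t,z,y)$. The norms $C^k_\eps$ and $H^s$ refer to the \emph{fast variables} $T=t/\eps$, $Z=z/\eps$, together with $y$. On a time slice we set
\[
|v|_s=\|v\|_{H^{s+1}}+\|\partial_Tv\|_{H^s}.
\]
Initial data are measured in the same way, with fields in $H^{s+1}$ and velocities in $H^s$.

\begin{definition}\label{def:nondeg}
The pair $(\gamma,m)$ is \emph{non-degenerate} if one of the following holds:
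\begin{enumerate}
\item[(a)] $dm$ is injective at every point of the circle $t=0$;
\item[(b)] $\vartheta$ and $q$ are independent of $z$, and $\partial_tm\neq0$ at $t=0$.
\end{enumerate}
\end{definition}

Case (b) is that of parallel strings. In that case we carry out all constructions among fields invariant under $z$-translations and $z\mapsto-z$. No symmetry is assumed in the estimates of Section \ref{sec:estimates}.

\begin{theorem}\label{th:main}
Let $(\gamma,m)$ be as above.
\begin{enumerate}
\item If there are solutions $U_\eps$ of \eqref{eq:EMH} with $U_\eps-U^0_\eps=O(\eps^2)$ in $C^2_\eps$ as $\eps\to0$, then $(\gamma,m)$ solves \eqref{eq:eff}.
\item If $(\gamma,m)$ is non-degenerate and solves \eqref{eq:eff}, then for small $\eps>0$ there are smooth solutions $U_\eps$ of \eqref{eq:EMH} on $\cW\times S^2$, with $U_\eps-U^0_\eps=O(\eps^2)$ in $C^k$ for every $k$.
\item For every sufficiently large even $s$, there are $C,\eps_0>0$ with the following property. Let $\eps<\eps_0$, and take smooth initial data which satisfy the constraints and are at distance $\delta\leqslant\eps^5$ from those of the solution $U_\eps$ in \textup{(2)}. Then they are induced by a solution $U$ on $\cW\times S^2$ with $\sup_t|U-U_\eps|_s\leqslant C\delta/\eps$.
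\end{enumerate}
\end{theorem}

\section{Linear stability}\label{sec:linear}

The goal of this section is to diagonalize the linearized equations at a product solution and to prove Theorem \ref{th:linear}.

\subsection{The wave gauge}

Given a background $\hat U$ and $U=\hat U+v$, define the gauge parameter
\[
\Theta(v)=\Big(g^{\rho\sigma}(\Gamma^\nu_{\rho\sigma}-\hat\Gamma^\nu_{\rho\sigma})-2\kappa(\hat F^{\nu\rho}\sa_\rho+\langle\hat D^\nu\hat\phi,\psi\rangle),\ \ g^{\rho\sigma}\hat\nabla_\rho\sa_\sigma-\langle i\hat\phi,\psi\rangle\Big).
\]
Its linearization is $-P^*_{\hat U}$. The \emph{reduced equations} are $\cR(v)=0$, where
\begin{equation}\label{eq:reduced}
\begin{split}
\cR(v)&=\cE(U)+P_U\Theta(v)\\
&=\cE(\hat U)+\bL v+(g^{\mu\nu}-\hat g^{\mu\nu})\hat\nabla_\mu\hat\nabla_\nu v+Q(v,\hat\nabla v).
\end{split}
\end{equation}
Here $\bL=d\cE-PP^*$ is evaluated at $\hat U$, and $Q$ is smooth and vanishes to second order. If $\cR(v)=0$, then
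\begin{equation}\label{eq:bianchi}
P_U^*P_U\Theta=0 .
\end{equation}
As usual \cite{CB}, it follows that a solution of the reduced equations solves $\cE(U)=0$, provided that its initial data satisfy the constraints and $\Theta=0$ initially.

We need the first order terms of $\bL$. In the linearization of \eqref{eq:EMH}, the terms containing $\nabla^\mu h_{\mu\nu}-\frac12\nabla_\nu\tr h$, $\nabla^\mu\sa_\mu$, $F_\nu{}^\rho\nabla_\mu\sa_\rho$ and the first derivatives of $\psi$ cancel against $PP^*$. Dropping hats, and modulo terms of order zero, what remains is
\begin{equation}\label{eq:firstorder}
\begin{split}
\bL v&\equiv\nabla^\mu\nabla_\mu v-\Big(2\kappa\big(F_\mu{}^\rho\nabla_\rho\sa_\nu+F_\nu{}^\rho\nabla_\rho\sa_\mu+g_{\mu\nu}F^{\rho\sigma}\nabla_\rho\sa_\sigma\big),\ F^{\rho\sigma}\nabla_\rho h_{\nu\sigma},\ 0\Big),\\
P^*P\zeta&\equiv-\nabla^\mu\nabla_\mu\zeta+\big(2\kappa F_\nu{}^\rho\nabla_\rho\lambda,\ -F^{\rho\sigma}\nabla_\sigma\xi_\rho\big).
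\end{split}
\end{equation}
In each first order term, the derivative is contracted with $F$.

For the rest of this section, the background is a product solution with stable divisor. Then $F$ is vertical, so with $\Box=-\partial_t^2+\partial_z^2$ we have
\[
\bL=\Box-\cL,\qquad P^*P=-\Box+\cG,
\]
for operators $\cL$ and $\cG$ of Laplace type on $\Sigma$. Since $d\cE$ is a Hessian, $\cL$ is symmetric for the integral of \eqref{eq:split}. Let $\Delta\geqslant0$ be the Laplacian on functions. Let $\cD\Psi$ be the derivative of $((D_1+iD_2)\phi,\,B-W)$ in the direction $\Psi$.

\begin{lemma}\label{lem:blocks}
\hfill
\begin{enumerate}
\item $\cG$ acts as $\Delta$ on horizontal gauge parameters and as $P_0^*P_0$ on vertical ones. Moreover $\cG(\nabla f,0)=(\nabla\Delta f,0)$.
\item $\cL$ acts as $\Delta$ on variations whose only component is $k$, and as $\cG$ on those whose only component is $\beta$. Moreover $\varrho(\cL v)=\Delta\varrho(v)$.
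\item If $\varrho(v)=0$, then $\Psi(\cL v)=\cL_\Psi\Psi(v)$, where $\cL_\Psi=\cD^*\cD+P_0P_0^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (1) holds because $\Ric$, $F$ and $D\phi$ are vertical, and because $(P\zeta,P\zeta)=|P_0\zeta|^2$ for vertical $\zeta$ independent of $x$.

Since $d\cE\circ P=0$ and $P$ commutes with $\Box$, we have $\cL P=P\cG$. We apply this identity to three gauge parameters and evaluate at $x=0$. The horizontal field $\xi_a=c_{ab}x^bf(y)$, with $c$ symmetric, has $P\xi$ equal to $k=2cf$. The vertical parameter $x^a\beta_a(y)$ has image $\beta$. This proves the first claim in (2). The horizontal field $\xi_a=c_af(y)$ has image $\beta_a=c_a(\nabla f,0)$, which gives the last claim in (1). Pairing $\cL v$ with $f\eta$ and using \eqref{eq:split}, we get $\varrho(\cL v)=\Delta\varrho(v)$.

By (2), if $\varrho(v)=0$ then $\Psi(\cL v)$ depends only on $\Psi(v)$, through a symmetric operator. Its quadratic form is $\|P_0^*\Psi\|^2$ plus the Hessian of $-\cS$, per unit area of $\RR^{1,1}$. On products, Bogomol'nyi's identity and the Gauss--Bonnet formula give
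\begin{equation}\label{eq:Bog}
\int_\Sigma\Big(\frac{B^2+|D\phi|^2+W^2}{2}-\frac K\kappa\Big)=\frac12\int_\Sigma\big(|(D_1+iD_2)\phi|^2+(B-W)^2\big),
\end{equation}
because $\pi\tau N=4\pi/\kappa$. Hence the Hessian is $\|\cD\Psi\|^2$.
\end{proof}

\subsection{Zero modes}

Let $\cK=\ker\cL$ and $\cH=\ker\cD\cap\ker P_0^*=\ker\cL_\Psi$.

\begin{proposition}\label{prop:kernel}
The map $\dot q\mapsto[\dot q]$ identifies $T_m\cM$ with a subspace of $\cK$, on which $\varrho=\dot V/V$ and $G$ is positive definite. It identifies $\ker dV$ with $\cH$, and
\[
\cK=\{\text{constant }k\}\oplus T_m\cM .
\]
In particular, every $w\in\cK$ satisfies $P^*w=0$ and is tangent to a curve of product solutions.
\end{proposition}

\begin{proof}
We have $d\cE[\dot q]=0$ and $P^*[\dot q]=0$, so $[\dot q]\in\cK$. Its component $\varrho$ is harmonic, hence constant, and has integral $\dot V$. If $\dot V=0$, then $[\dot q]\in\cH$ by Lemma \ref{lem:blocks}(3).

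By uniqueness, $[\dot q]=0$ along the orbits of $\GL(2,\CC)$. Conversely, suppose that $G(\dot q,\dot q)=0$. Linearizing $B=W$ gives $\varrho B=0$, so $[\dot q]=0$ and $\dot V=0$. Then $\dot q=P\zeta$, where $\xi$ preserves the complex structure. So $\dot{\mathsf s}$ is induced by an infinitesimal automorphism of $(\PP^1,\mathcal O(N))$, and is tangent to the orbit.

Next, let $\Psi\in\cH$. Let $\mathcal O$ be the span of the image of $P_0$ and of the variations $(0,(\partial_2f,-\partial_1f),f\phi)$, generated by the non-unitary gauge transformations $e^{f}$. The product of $\Psi$ with such a variation is $\int f\,\delta(B-W)=0$, so $\cH\perp\mathcal O$. Since $H^1(\PP^1,T\PP^1)$ and $H^1(\PP^1,\mathcal O_{\PP^1})$ vanish, $\Psi$ is congruent modulo $\mathcal O$ to a variation $(0,0,\psi)$. The section $\psi$ is holomorphic, because $\Psi$ and $\mathcal O$ satisfy the linearization of the first equation in \eqref{eq:EB}. Varying $\mathsf s$ in the direction of $\psi$, with $V$ fixed, we get $[\dot q]\in\cH$ congruent to $\Psi$ modulo $\mathcal O$. Therefore $[\dot q]=\Psi$.

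Finally, let $v\in\cK$. By Lemmas \ref{lem:ghost} and \ref{lem:blocks}, $\beta=0$ and $\varrho$ is constant. Subtracting an element of $T_m\cM$, we may assume that $\varrho=0$. Then $\Psi\in\cH$, so we may also assume that $\Psi=0$. The remaining component $k$ is harmonic, hence constant.
\end{proof}

\subsection{Diagonalization}

Let $\cL^\flat=\Delta\oplus\cG\oplus\Delta\oplus\cL_\Psi$ act on $(k,\beta,\varrho,\Psi)$. It is self-adjoint and non-negative for the \emph{positive} $L^2$ product, in which the four components are orthogonal and horizontal indices are summed with the Euclidean metric. The difference $\cL-\cL^\flat$ has order one.

\begin{proposition}\label{prop:diag}
There is a pseudodifferential operator $J$ of order zero, depending smoothly on $(V,\mathsf s)$, such that the operator
\[
\cT(k^\circ,p,\beta,\varrho,\Psi)=(k^\circ,\ p-2\kappa J^*\Psi,\ \beta,\ \varrho,\ \Psi-J\varrho)
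\]
satisfies $\cT\cL=\cL^\flat\cT$.
\end{proposition}

\begin{proof}
Let $v_V=[V\partial_Vq]\in\cK$, which has $\varrho=1$. For a function $f$ with mean $\bar f$, define
\[
\cI f=\bar f\,v_V-P\big(\nabla\Delta^{-1}(f-\bar f),0\big).
\]
The only components of $\cI f$ are $\varrho=f$ and $\Psi=:Jf$. By Lemma \ref{lem:blocks}(1) and $\cL P=P\cG$, we have $\cL\cI=\cI\Delta$. Applying Lemma \ref{lem:blocks}(3) to $v-\cI\varrho(v)$, we see that $v\mapsto\Psi-J\varrho$ intertwines $\cL$ with $\cL_\Psi$.

Let $\cI^*$ be the adjoint of $\cI$ for the indefinite form. Then $\cI^*\cL=\Delta\cI^*$, and $-2\kappa\,\cI^*v=p-2\kappa J^*\Psi$ by \eqref{eq:split}. The other components are covered by Lemma \ref{lem:blocks}(2) and the symmetry of $\cL$.
\end{proof}

Note that $\cT-1$ is strictly triangular, so $\cT$ is invertible. Let $\Pi^\flat$ be the orthogonal projection onto $\ker\cL^\flat$. Then $\Pi=\cT^{-1}\Pi^\flat\cT$ is the projection onto $\cK$ along the image of $\cL$, and this image is the orthogonal complement of $\cK$ for \eqref{eq:split}. We write $\cL^{-1}$ for the inverse of $\cL$ on its image. Since $\dim\cK$ is constant, all these operators depend smoothly on $(V,\mathsf s)$.

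\begin{proof}[Proof of Theorem \ref{th:linear}]
Let $d\cE(v)=0$. Solve the wave equation $P^*P\zeta=P^*v$, and put $u=\cT(v-P\zeta)$. Then $\partial_t^2u+(\cL^\flat-\partial_z^2)u=0$. The operator $\cL^\flat-\partial_z^2$ on $S^1\times\Sigma$ is elliptic, self-adjoint and non-negative, with kernel $\cT\cK$. The component of $u$ in the kernel is affine in $t$, and the rest is bounded in every Sobolev norm.
\end{proof}

\section{Approximate solutions and the constraints}\label{sec:approx}

In this section we derive the effective equations, solve the field equations to all orders in $\eps$, and correct the resulting initial data.

\subsection{The effective action}

We call the component $\beta$ of a variation, and the horizontal part of a gauge parameter, \emph{odd}. The other components are \emph{even}. Changing the sign of $\eps$ fixes $U^0_\eps$ and reverses the horizontal frame. Hence, in any natural expansion in powers of $\eps$, the odd powers reverse parity and the even powers preserve it. An operator is \emph{fibrewise} if it does not involve $\partial_t$ or $\partial_z$. A family $\hat U_\eps$ is \emph{admissible} if $\hat U_\eps-U^0_\eps=O(\eps^2)$ in $C^k$ for every $k$.

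For $U^0_\eps$ we have $F_{ai}=O(\eps)$, $F_{ab}=O(\eps^2)$, and
\[
\nabla_i=\nabla_i^\Sigma+O(\eps),\qquad\nabla_a=\eps\Omega^{-1}e_a+O(\eps),
\]
where the errors are endomorphisms. Therefore \eqref{eq:firstorder} gives, at an admissible background,
\begin{equation}\label{eq:expand}
\begin{split}
\bL&=-\cL+\eps\cL_1+\eps^2(\Omega^{-2}\Box+\cL_2)+O(\eps^3),\\
P^*P&=\cG+\eps\cG_1+\eps^2(-\Omega^{-2}\Box+\cG_2)+O(\eps^3).
\end{split}
\end{equation}
Here $\cL_1$ and $\cG_1$ are fibrewise, have order one, and reverse parity. Each term of $\cL_2$ and $\cG_2$ contains at most one derivative in $x$.

\begin{lemma}\label{lem:residual}
We have $\cE(U^0_\eps)=\eps^2r+O(\eps^3)$, and $\Pi r=0$ if and only if $(\gamma,m)$ solves \eqref{eq:eff}.
\end{lemma}

\begin{proof}
The term of order zero vanishes by \eqref{eq:EB}. The term of order one is odd. By the Codazzi equation, $2\Ric(e_a,\cdot)$ equals $\Div h_a-d\tr h_a$ on the fibres, to leading order. Since $\tr h_a=2\partial_aV/V$ is constant on the fibres, \eqref{eq:EMH} and \eqref{eq:velocity} show that this term is $\Omega^{-1}P^*[\partial_aq]=0$.

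The ansatz \eqref{eq:ansatz} makes sense for any Lorentzian metric $\gamma$. Let $\hat\gamma=V^{-1/2}\gamma$ and $\varrho_a=\partial_aV/V$. O'Neill's formula for the scalar curvature of a submersion gives
\[
R=2K+\eps^2\Big(R_{\hat\gamma}-\hat\gamma^{ab}\big(\tfrac14h_a\cdot h_b+\varrho_a\varrho_b+2\hat\nabla_a\varrho_b\big)\Big)+O(\eps^4).
\]
By \eqref{eq:Bog}, the term of order $\eps^{-2}$ in the action vanishes. Up to boundary terms, $\cS(U^0_\eps)=\cS_{\rm eff}+O(\eps^2)$, where
\begin{align*}
\cS_{\rm eff}&=\int_\cW\Big(\frac1{2\kappa}\Big(VR_{\hat\gamma}+\frac{|dV|^2_{\hat\gamma}}{2V}\Big)-\frac12|dm|_{\hat\gamma}^2-\int_\Sigma\Upsilon\Big)\vol_{\hat\gamma}\\
&=\int_\cW\Big(\frac{VR_\gamma}{2\kappa}-\frac12|dm|_\gamma^2-\cU\Big)\vol_\gamma .
\end{align*}
The Euler--Lagrange equations of $\cS_{\rm eff}$ are \eqref{eq:eff}.

A compactly supported variation of $(\gamma,m)$ changes $U^0_\eps$ by $w+P\zeta+O(\eps)$. Here $\zeta=\zeta(\dot q)$, and $w=\delta\hat\gamma+[\dot q]$ is an arbitrary compactly supported section of $\cK$, by Proposition \ref{prop:kernel}. The term $P\zeta$ does not contribute to $\delta\cS$. Letting $\eps\to0$, we obtain $\delta\cS_{\rm eff}=\int_\cW\int_\Sigma(r,w)\vol_{\hat\gamma}$.
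\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(1)]
Let $v=U_\eps-U^0_\eps$. Then $\eps^2r+d\cE(v)=O(\eps^3)$, where $d\cE$ is taken at $U^0_\eps$. Pair this with a compactly supported section $w$ of $\cK$, and integrate by parts. The adjoint of $d\cE$ sends $w$ to $O(\eps)$, because the frozen operator is symmetric and kills $\cK$. Hence $\int(r,w)=O(\eps)$, and so $\Pi r=0$.
\end{proof}

\subsection{The constraint equations}

Let $n$ be the future unit normal to $t=0$. Initial data $d$ consist of the restrictions $(\bar g,\bar A,\phi)$ and of the velocities $(\dot g,E,\pi)=(\Lie_ng,\iota_nF,D_n\phi)$. The constraints are $\cC(d)=0$, where, for spatial indices $j,l$,
\begin{align*}
\cC_0&=\bar R+\tfrac14\big((\tr\dot g)^2-|\dot g|^2\big)-\kappa\big(|E|^2+\tfrac12\bar F_{jl}\bar F^{jl}+|\pi|^2+|\bar D\phi|^2+W^2+2\eps^2\Upsilon\big),\\
\cC_j&=(\Div\dot g-d\tr\dot g)_j-2\kappa\big(\bar F_j{}^lE_l+\langle\bar D_j\phi,\pi\rangle\big),\\
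\cC_A&=\Div E-\langle i\phi,\pi\rangle .
\end{align*}
Up to sign, these are the normal components of $\cE$, after reversing the trace of its first entry. We regard $\cC$ as a gauge parameter, with horizontal components $(\cC_0,\cC_1)$. Let $\Pi_0$ be the projection onto $\ker\cG$, which averages these two components over the fibres.

We use two kinds of variations of the data. The first is a version of the conformal method. For $\Xi=(f,X,\lambda)$, where $X$ is a vector field on the slice, $\cB\Xi$ is the variation
\begin{gather*}
\delta\bar g=-\tfrac12f\bar g,\qquad\delta\dot g=\Lie_X\bar g-\tfrac12(\Div X)\bar g,\\
\delta E=\iota_X\bar F+d\lambda,\qquad\delta\pi=\bar D_X\phi+i\lambda\phi .
\end{gather*}
The second changes the velocities of the moduli. For a section $\dot w=(b,\Psi)$ of $\RR\oplus\cH$ over $S^1$, we add $b$ to $\dot g_{11}$ and $\Psi$ to the vertical part of $(\dot g,E,\pi)$. Define a bundle map $M\colon\RR\oplus\cH\to\RR^2$ by
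\[
M(b,\Psi)_a=\frac{1}{\Omega V}\big(b\,\partial_aV-2\kappa\,G(\partial_am,\Psi)\big).
\]
A vector $c^a$ annihilates the image of $M$ if and only if $c^a\partial_am$ lies in $\ker dV=\cH$ and is orthogonal to $\cH$, that is, if and only if $c^a\partial_am=0$. So in case (a) of Definition \ref{def:nondeg}, $M$ has a smooth right inverse $M^{-1}$. In case (b), $\cC_1$ vanishes by symmetry, and the same is true of the first component of $M$.

\begin{lemma}\label{lem:constraints}
Let $\cC'$ be the linearization of $\cC$ at the data of an admissible family.
\begin{enumerate}
\item If a variation is bounded in every $C^k$, then its image under $\Pi_0\cC'$ is $O(\eps)$.
\item $\cC'\dot w=O(\eps)$ and $\Pi_0\cC'\dot w=\eps M\dot w+O(\eps^2)$.
\item $\cC'\cB=\Omega^{-2}\partial_Z^2-\cG+O(\eps)$.
\end{enumerate}
In \textup{(2)} and \textup{(3)}, the errors are differential operators in $(Z,y)$, of orders at most one and two respectively, with coefficients of the stated size.
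\end{lemma}

\begin{proof}
For (1), it suffices to consider $Z$-independent variations of a product. The variation of $\cC_1$ is then a divergence on $\Sigma$. That of $\cC_0$ is the sum of $\Delta\delta\bar g_{11}$ and a term whose integral vanishes by \eqref{eq:Bog}.

For (2), we may work at $U^0_\eps$. Write $\Psi=(h,\sa,\psi)$, with $h$ trace-free. The variations of $\cC_A$ and of the vertical components $\cC_i$ are $-P_0^*\Psi+O(\eps)=O(\eps)$. In $\cC_1$, the derivatives of $b$ cancel, and the covariant derivative of the unit vector $\eps\Omega^{-1}e_z$ along the fibres is $\frac12\eps\Omega^{-1}h_z$. Using \eqref{eq:velocity}, both for $a=0$ and for $a=1$ we find
\[
\delta\cC_a=\eps\Omega^{-1}\Big(b\varrho_a-\tfrac12h_a\cdot h-2\kappa\big(\sa_a\cdot\sa+\langle\psi_a,\psi\rangle\big)\Big)+O(\eps^2).
\]
Averaging over the fibre gives (2).

For (3), we again compute on a product. Then $\delta\cC_0=\nabla^j\nabla_jf+\frac f2\big(2K-\kappa(2B^2+|D\phi|^2)\big)$, and the last bracket vanishes by \eqref{eq:EB}. The variation of the other constraints is $-P^*P(X,\lambda)$.
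\end{proof}

\subsection{Solution to all orders}

From now on, $(\gamma,m)$ is a non-degenerate solution of \eqref{eq:eff}.

\begin{proposition}\label{prop:formal}
There is an admissible family $\hat U_\eps$ such that $\cE(\hat U_\eps)=O(\eps^\infty)$ in every $C^k$.
\end{proposition}

\begin{proof}
We take $U^0_\eps$ as background and look for a formal series $v=\sum_{j\geqslant2}\eps^jv_j$, with $v_j$ of the same parity as $j$, such that $\cR(v)=0$ and $\Theta(v)=0$. Borel's lemma then gives the result.

\emph{Step 1: the reduced equations.} Let $\cQ$ be the quadratic part of $\cR$ at $\eps=0$, which is fibrewise. We claim that $\Pi\cQ(w,w)=0$ for $w\in\cK$. By Proposition \ref{prop:kernel}, there is a curve $\theta w+\theta^2w'+\cdots$ of exact product solutions. Along it $\cR=P_U\Theta$, and $\Theta=\theta^2\Theta''+\cdots$ because $P^*w=0$. Hence $\cQ(w,w)=\cL w'+P\Theta''$. Both terms are orthogonal to $\cK$, which proves the claim.

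At order $j$, the equation $\cR(v)=0$ reads $\cL v_j=f_j$, where $f_j$ depends on $v_2,\dots,v_{j-1}$. It is solvable if and only if $\Pi f_j=0$, and then $v_j=w_j+\cL^{-1}f_j$ for a section $w_j$ of $\cK$. For odd $j$ the condition holds by parity, and we take $w_j=0$. For $j=2$ it is Lemma \ref{lem:residual}. For even $j$, by \eqref{eq:expand} and the claim, the condition $\Pi f_{j+2}=0$ takes the form
\begin{equation}\label{eq:transport}
\Pi\Big(\Omega^{-2}\Box w_j+\cL_2w_j+\cL_1\cL^{-1}\cL_1w_j+2\cQ(\cL^{-1}r,w_j)\Big)=\text{known terms}.
\end{equation}
This is a linear wave equation for a section of the finite rank bundle $\cK\to\cW$. We can therefore solve $\cR(v)=0$ with arbitrary Cauchy data for the $w_j$.

\emph{Step 2: the leading gauge error.} Suppose that $\Theta=\eps^lX+\eps^{l+1}\Theta_{l+1}+\cdots$, where $l\geqslant2$. By \eqref{eq:bianchi} and \eqref{eq:expand}, $\cG X=0$. So $X$ is horizontal and constant on the fibres, and it vanishes by parity if $l$ is even. Let $l$ be odd. The next order gives $\Theta_{l+1}=-\cG^{-1}\cG_1X$. Applying $\Pi_0$ to the order $l+2$, we obtain a homogeneous linear wave equation for $X$ on $\cW$.

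Since $\cE(U)=-P_U\Theta$ and $X$ is constant on the fibres, the constraints are $O(\eps^{l+1})$. Let $\bar c$ be the coefficient of $\eps^{l+1}$ in $\Pi_0\cC$. If $X=0$ on $t=0$, then $\Theta=O(\eps^{l+2})$ there, and only $\partial_tX$ contributes to $P_U\Theta$ at order $l+1$. This gives $\bar c_a=\Omega^{-1}\partial_tX_a$. We conclude that $X\equiv0$ as soon as $X$ and $\bar c$ vanish on $t=0$.

\emph{Step 3: removing the error.} Add to $w_{l-1}$ the solution $w$ of the homogeneous equation \eqref{eq:transport} with $w=0$ and $\Omega^{-1}\partial_tw=(\dot k,\dot\Psi)$ on $t=0$. Here $\dot k$ is constant on the fibres and $\dot\Psi\in\cH$. Solve again for the higher terms. The series changes by
\[
\eps^{l-1}w+\eps^l\cL^{-1}\cL_1w+O(\eps^{l+1}).
\]
Since $P^*w=0$ fibrewise, we still have $\Theta=O(\eps^l)$. On $t=0$, $X_0$ changes by $-\frac12(\dot k_{00}+\dot k_{11})$ and $X_1$ changes by $-\dot k_{01}$. The initial data change by $\eps^l\dot w+O(\eps^{l+1})$, where $\dot w=(\dot k_{11},\dot\Psi)$. By Lemma \ref{lem:constraints}(1) and (2), $\bar c$ changes by $M\dot w$.

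We choose $\dot w=-M^{-1}\bar c$, and then choose $\dot k_{00}$ and $\dot k_{01}$ so that $X=0$ on $t=0$. By Step 2, the new series has $\Theta=O(\eps^{l+2})$. The correction does not affect $v_j$ for $j<l-1$, so the iteration converges as a formal series.
\end{proof}

\begin{proposition}\label{prop:data}
For small $\eps$, there are smooth solutions of the constraints which differ from the data $\hat d$ of $\hat U_\eps$ by $O(\eps^\infty)$ in every $H^s$.
\end{proposition}

\begin{proof}
Fix $s\geqslant4$. Choose an even function $\theta\geqslant0$ in $C_c^\infty(\RR)$ with $\theta(0)=1$, and put
\[
\Pi_0'=\theta(-i\partial_Z)\Pi_0,\qquad\cA_0=\Omega^{-2}\partial_Z^2-\cG-\Pi_0' .
\]
By Lemmas \ref{lem:ghost} and \ref{lem:blocks}, $-\cA_0$ is coercive on $H^1$, uniformly for small $\eps$. Hence $\cA_0\colon H^{s+1}\to H^{s-1}$ has a uniformly bounded inverse. Given $f$ of norm one in $H^{s-1}$, define successively
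\begin{gather*}
\Xi_1=\cA_0^{-1}f,\qquad\dot w=-\eps^{-1}M^{-1}\Pi_0'\Xi_1,\\
f_1=(1-\Pi_0)\cC'\dot w,\qquad\Xi_2=-\cA_0^{-1}f_1 .
\end{gather*}
By Lemma \ref{lem:constraints}(2), $f_1$ is bounded and $\cC'\dot w=f_1-\Pi_0'\Xi_1+O(\eps)$. Since $\Pi_0f_1=0$ and $[\Pi_0,\cA_0]=O(\eps)$, we have $\Pi_0\Xi_2=O(\eps)$. Then Lemma \ref{lem:constraints}(3) gives
\[
\cC'\big(\cB(\Xi_1+\Xi_2)+\dot w\big)=f+O(\eps).
\]
By a Neumann series, $\cC'$ has a right inverse of norm $O(\eps^{-1})$.

The map $\cC$ has uniformly bounded second derivative near $\hat d$, and $\cC(\hat d)=O(\eps^\infty)$. The contraction principle therefore gives a solution $d=\hat d+\cB\Xi+\dot w$, with corrections of size $O(\eps^\infty)$. Because of the cut-off $\theta$, the term $\dot w$ is $O(\eps^\infty)$ in all Sobolev norms. The equation $\cC(d)=0$ is elliptic for $\Xi$, so elliptic regularity gives the same for $\Xi$.
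\end{proof}

\section{A priori estimates}\label{sec:estimates}

In this section we control solutions of the reduced equations for $|T|\leqslant C/\eps$, and complete the proof of Theorem \ref{th:main}. We fix an admissible background $\hat U$ and a large even integer $s$. By symmetry, we only consider $T\geqslant0$.

\subsection{The basic estimate}

The fibre metrics are conformal to each other, so the splitting of $\VV$ is independent of $x$. After rescaling each summand by a power of the conformal factor, the positive $L^2$ product is also independent of $x$. We fix a unitary connection $\nabla$ on $\VV\to S^2$ which preserves the splitting. In this section $(\cdot,\cdot)$ and $\|\cdot\|$ denote the positive $L^2$ product and norm on a time slice, and $\|u\|_y=\|u\|+\|\nabla u\|$. The index $a$ ranges over $T,Z$. We absorb a factor $\Omega^2$ into $\cL$, $\cL^\flat$ and $\cL_1$.

Suppose that $\cR(v)=0$ and $|v|_s\leqslant\eps^3$ on some time interval. Divide \eqref{eq:reduced} by $g^{TT}$ and use \eqref{eq:expand}. We obtain $\bP v=f$, where $\|f\|_{H^s}\leqslant C(\|\cE(\hat U)\|_{H^s}+|v|_s^2)$ and
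\[
\bP u=\partial_T^2u-\partial_Z^2u+\cL u+c^{\mu\nu}\nabla_\mu\nabla_\nu u-\eps\cL_1u+\eps b^a\partial_au+\eps^2(b^i\nabla_iu+bu).
\]
The coefficients $b$ are bounded endomorphisms. The $c^{\mu\nu}$ are real functions, with
\begin{equation}\label{eq:coeff}
c^{TT}=0,\qquad c^{ai}=O(\eps),\qquad c^{ab},\,c^{ij}=O(\eps^2).
\end{equation}
Each $c^{\mu\nu}$ is the sum of a term satisfying \eqref{eq:coeff} in every $C^k$, and a term whose norm $|\cdot|_s$ is $O(\eps^3)$. So \eqref{eq:coeff} holds with as many spatial derivatives as we need, and it improves by a factor $\eps$ when $\partial_a$ is applied. Define
\[
\cN(u)=\|\partial_Tu\|+\|\partial_Zu\|+\|(1-\Pi)u\|_y+\eps\|u\| .
\]
Note that $\cN(u)\leqslant C|u|_0$ and $\eps|u|_0\leqslant C\cN(u)$.

\begin{lemma}\label{lem:basic}
For every smooth $u$, and uniformly in $\eps$ and $T\leqslant C/\eps$,
\[
\cN(u)(T)\leqslant C\Big(\cN(u)(0)+\int_0^T\|\bP u\|\Big).
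\]
\end{lemma}

\begin{proof}
Write $\cN=\cN(u)$, and call a term \emph{negligible} if its norm is at most $C\eps\cN$. The terms of $\bP u$ containing $b$ are negligible, and so is $\eps\cL_1(1-\Pi)u$.

\emph{Step 1: the symmetrizer.} Put $\partial'=\eps\partial_Z$ and $\langle\nabla\rangle^2=1+\nabla^*\nabla$, and define
\begin{gather*}
\mathsf H=\langle\nabla\rangle^2-\partial'^2,\qquad\chi=\langle\nabla\rangle^2\mathsf H^{-1},\qquad\chi'=1-\chi,\\
S=1+(\cT-1)\chi=\cT-(\cT-1)\chi' .
\end{gather*}
As $S-1$ is strictly triangular, $S$ and $S^{-1}$ are uniformly bounded for $\|\cdot\|$ and $\|\cdot\|_y$. By the spectral theorem,
\begin{equation}\label{eq:chi}
\|\chi'u\|_y\leqslant C\eps\|\partial_Zu\|,\qquad\|\langle\nabla\rangle^{-1}\chi\,\partial'u\|\leqslant\|u\| .
\end{equation}
Let $\tilde u=Su$ and $\tilde u_\perp=(1-\Pi^\flat)\tilde u$. From \eqref{eq:chi} and $[S,\partial_a]=O(\eps)$, we see that $\cN$ is equivalent to $\|\partial_T\tilde u\|+\|\partial_Z\tilde u\|+\|\tilde u_\perp\|_y+\eps\|\tilde u\|$.

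\emph{Step 2: commutators.} The operator $\mathsf H$ is uniformly elliptic in the variables $(Z/\eps,y)$, in which we count orders in this step. For any operator $\cA$,
\begin{equation}\label{eq:resolvent}
[\chi',\cA]=-[\partial'^2,\cA]\mathsf H^{-1}+\partial'^2\mathsf H^{-1}[\mathsf H,\cA]\mathsf H^{-1}.
\end{equation}
Let $\cA$ be a fibrewise differential operator of order $j\leqslant2$, with scalar principal symbol and with coefficients bounded together with sufficiently many derivatives. By \eqref{eq:resolvent}, $[\chi,\cA]$ has order $j-1$. Also, $[\cT,\cA]$ is a fibrewise operator of order $j-1$ \cite{Taylor}. We have
\[
[S,\cA]=[\cT,\cA]\chi+(\cT-1)[\chi,\cA].
\]
With \eqref{eq:coeff}, this gives
\begin{align*}
\|[S,c^{ai}\nabla_i]\partial_au\|&\leqslant C\eps\|\partial_au\|,\\
\|[S,c^{ij}\nabla_i\nabla_j]u\|&\leqslant C\eps^2(\|u\|_y+\|\partial'u\|),\\
\|[S,c^{Za}]\partial_Z\partial_au\|&=\eps^{-1}\|[S,c^{Za}]\partial'\partial_au\|\leqslant C\eps\|\partial_au\| .
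\end{align*}
The last line uses the second inequality in \eqref{eq:chi}, and is the reason for the cut-off. Since $\chi$ commutes with $\partial_a$ and $\cT$ depends on the slow variables, the commutators of $S$ with $\partial_T$ and $\partial_Z$ also produce negligible terms.

It remains to treat $\cL$. By Proposition \ref{prop:diag},
\[
S\cL-\cL^\flat S=(\cL-\cL^\flat)\chi'-(\cT-1)[\chi',\cL].
\]
The first term is negligible on $u$ by \eqref{eq:chi}, because $\cL-\cL^\flat$ has order one. For the second, use \eqref{eq:resolvent} with $\cA=\cL$, and move one factor $\partial'$ to the right. Each time $\partial'$ falls on a coefficient it produces a factor $\eps^2$, and $[\mathsf H,\cL]$ has order three. Hence $\|[\chi',\cL]u\|\leqslant C(\|\partial'u\|+\eps^2\|u\|)$, which is negligible.

Finally, let $u_1=\cL_1\Pi u$. It is odd, so $Su_1=u_1$. Moreover $\|u_1\|\leqslant C\|u\|$ and $\|\partial_Tu_1\|\leqslant C\cN$. We have shown that
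\begin{equation}\label{eq:conj}
\partial_T^2\tilde u-\partial_Z^2\tilde u+\cL^\flat\tilde u+c^{\mu\nu}\nabla_\mu\nabla_\nu\tilde u-\eps u_1=S\bP u+\text{negligible terms}.
\end{equation}

\emph{Step 3: the energy.} Let $\dot\Pi=\partial_t\Pi^\flat$, which is a fibrewise smoothing operator with even values. We pair \eqref{eq:conj} with
\[
\partial_T\tilde u-\eps\dot\Pi\tilde u=\partial_T\tilde u_\perp+\Pi^\flat\partial_T\tilde u,
\]
whose norm is $O(\cN)$. Write $\sim$ for equality up to $O(\eps\cN^2)$. The second expression for the multiplier gives
\[
2(\cL^\flat\tilde u,\partial_T\tilde u-\eps\dot\Pi\tilde u)=2(\cL^\flat\tilde u_\perp,\partial_T\tilde u_\perp)\sim\tfrac{d}{dT}(\cL^\flat\tilde u,\tilde u).
\]
Odd sections are orthogonal to the images of $\Pi^\flat$ and $\dot\Pi$. Hence
\[
\eps(u_1,\partial_T\tilde u-\eps\dot\Pi\tilde u)=\eps(u_1,\partial_T\tilde u_\perp)\sim\tfrac{d}{dT}\,\eps(u_1,\tilde u_\perp).
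\]
Integration by parts gives $\eps(\partial_T^2\tilde u,\dot\Pi\tilde u)\sim\frac d{dT}\eps(\partial_T\tilde u,\dot\Pi\tilde u)$, while the products of $\eps\dot\Pi\tilde u$ with $\partial_Z^2\tilde u$ and $c^{\mu\nu}\nabla_\mu\nabla_\nu\tilde u$ are $\sim0$. For the remaining term,
\[
2(c^{\mu\nu}\nabla_\mu\nabla_\nu\tilde u,\partial_T\tilde u)\sim-\tfrac d{dT}\sum_{\mu,\nu\neq T}(c^{\mu\nu}\nabla_\mu\tilde u,\nabla_\nu\tilde u).
\]
Here each factor $\nabla_i\tilde u$ in an error term costs $\eps^{-1}$, and this is compensated by \eqref{eq:coeff} and its improvement for $\partial_ac^{\mu\nu}$. Thus the quantity
\begin{align*}
\mathbf E={}&\|\partial_T\tilde u\|^2+\|\partial_Z\tilde u\|^2+(\cL^\flat\tilde u,\tilde u)+C_0\eps^2\|\tilde u\|^2\\
&-\sum_{\mu,\nu\neq T}(c^{\mu\nu}\nabla_\mu\tilde u,\nabla_\nu\tilde u)-2\eps(\partial_T\tilde u,\dot\Pi\tilde u)-2\eps(u_1,\tilde u_\perp)
\end{align*}
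satisfies $\frac{d}{dT}\mathbf E\leqslant C\eps\cN^2+C\cN\|\bP u\|$. The second line is bounded by $C\cN(\eps\|\tilde u\|+\eps\cN)$. By the spectral gap of $\cL^\flat$, the energy $\mathbf E$ is therefore equivalent to $\cN^2$ for $C_0$ large and $\eps$ small. Gronwall's inequality concludes the proof.
\end{proof}

\subsection{The nonlinear estimate}

\begin{proposition}\label{prop:nonlinear}
There are $C,\eps_0>0$ with the following property. Let $\eps<\eps_0$, and let $d$ be a smooth solution of the constraints at distance $\delta_0$ from the data of $\hat U$. Suppose that
\[
\delta:=\delta_0+\eps^{-1}\sup_t\|\cE(\hat U)\|_{H^s}\leqslant\eps^5 .
\]
Then $d$ is induced by a smooth solution $\hat U+v$ of \eqref{eq:EMH} on $\cW\times S^2$, and $\sup_t|v|_s\leqslant C\delta/\eps$.
\end{proposition}

\begin{proof}
On $t=0$, choose the lapse, the shift and $A(n)$ to be those of $\hat U$, and choose their time derivatives so that $\Theta=0$. Then $|v|_s(0)\leqslant C\delta_0$. The reduced equations form a quasilinear wave system. They have a smooth solution which continues as long as $|v|_s$ stays small, and this solution satisfies \eqref{eq:EMH} \cite{CB,Taylor}.

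Consider an interval $[0,T]$ on which $|v|_s\leqslant\eps^3$, and put $\delta_1=|v|_s(0)+\int_0^T\|f\|_{H^s}$. Lemma \ref{lem:basic} gives $|v|_0\leqslant C\delta_1/\eps$. Let $\cA=(\cL-\partial_Z^2)^{s/2}$ and $v'=\cA v$. By elliptic regularity and interpolation,
\[
|v|_s\leqslant C(\cN(v')+|v|_0).
\]
The operator $\cA$ commutes with $\cL-\partial_Z^2$, and its coefficients depend on the slow time. All the other terms of $\bP-\partial_T^2$ have coefficients of size $O(\eps)$ and contain at most one time derivative, and those of second order are scalar. The Moser commutator estimates \cite{Taylor} therefore give $\|[\bP,\cA]v\|\leqslant C\eps|v|_s$. Consequently
\[
\|\bP v'\|\leqslant C\big(\|f\|_{H^s}+\eps\cN(v')+\delta_1\big).
\]
Lemma \ref{lem:basic} and Gronwall's inequality yield $\cN(v')\leqslant C\delta_1/\eps$. Hence
\[
\sup|v|_s\leqslant C\delta_1/\eps\leqslant C\delta/\eps+C\eps^{-2}\sup|v|_s^2 .
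\]
The last term is at most $C\eps\sup|v|_s$ and can be absorbed. Thus $|v|_s\leqslant C\delta/\eps\leqslant C\eps^4$, which improves the assumption $|v|_s\leqslant\eps^3$. By continuity, the solution exists on all of $\cW\times S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(2) and (3)]
Apply Proposition \ref{prop:nonlinear} to the background of Proposition \ref{prop:formal} and the data of Proposition \ref{prop:data}. The solution $U_\eps=\hat U_\eps+v$ does not depend on $s$, and $|v|_s=O(\eps^\infty)$ for every $s$. The equation gives the same bound for all time derivatives. This proves (2), and shows that $U_\eps$ is admissible. Part (3) is Proposition \ref{prop:nonlinear} with background $U_\eps$.
\end{proof}

\section{Proof of Theorem \ref{th:reconnect}}\label{sec:reconnect}

In this section $\Upsilon=0$. We first solve the effective equations, using the area as time in the manner of Gowdy \cite{Gowdy}, and then choose data which cross the locus of multiple points.

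\subsection{The area as time}

\begin{proposition}\label{prop:areal}
Let $m_0$ be a smooth loop in $\{V=V_1\}\subset\cM$, and let $m_1$ be a vector field along it such that
\begin{equation}\label{eq:matching}
dV(m_1)=1,\qquad\int_{S^1}G(m_1,\partial_zm_0)\,dz=0 .
\end{equation}
For $t$ near $0$, there is a solution of \eqref{eq:eff} with $V=V_1+t$ and $(m,\partial_tm)=(m_0,m_1)$ at $t=0$. It is non-degenerate if $m_0$ is immersed, or if $m_0$ and $m_1$ are constant. If $N$ is odd, it exists for all $t>4\pi N/\tau-V_1$.
\end{proposition}

\begin{proof}
Let $\partial_\pm=\partial_t\pm\partial_z$. If $V=V_1+t$, the equations \eqref{eq:eff} become
\[
2\partial_\pm\vartheta=\kappa|\partial_\pm m|^2,\qquad\nabla_+\partial_-m=\kappa^{-1}(\partial_+\partial_-\vartheta)\grad V .
\]
We solve the semilinear wave equation
\[
\nabla_+\partial_-m=\mu\grad V,\qquad\mu=-\frac{\operatorname{Hess}V(\partial_+m,\partial_-m)}{|dV|^2},
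\]
in orbifold charts. The solution lifts to the space of pairs $(V,\mathsf s)$, because $\GL(2,\CC)$ is connected. The choice of $\mu$ gives $\partial_+\partial_-V=0$, so $V=V_1+t$. It follows that
\begin{equation}\label{eq:char}
\partial_\mp|\partial_\pm m|^2=2\mu .
\end{equation}
Hence the equations for $\partial_\pm\vartheta$ are compatible, and imply $\partial_+\partial_-\vartheta=\kappa\mu$. They give $\partial_z\vartheta=\kappa G(\partial_tm,\partial_zm)$, so $\vartheta$ is periodic by \eqref{eq:matching}. Non-degeneracy follows from $dV(m_1)=1$ and $dV(\partial_zm_0)=0$.

If $N$ is odd, every semistable divisor is stable, so $V$ is a proper function on $\cM$. On a compact range of areas we then have $|\mu|\leqslant C|\partial_+m||\partial_-m|$. By \eqref{eq:char}, the derivative of $|\partial_\pm m|$ along $\partial_\mp$ is bounded by $C|\partial_\mp m|$. Integrating along characteristics and using Gronwall's inequality, we find that $dm$ stays bounded. The solution therefore continues.
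\end{proof}

\subsection{Reconnection}

We use the local model familiar from the physics literature \cite{SR,HH}; see \cite{GJ} for its realization in Minkowski space.

\begin{proof}[Proof of Theorem \ref{th:reconnect}]
Let $y$ be an affine coordinate on $\PP^1$, and let $\mathsf s_0$ be a polynomial with $N-2$ simple non-zero roots. For small $\ell>0$, consider the loop $m_0$ of area $V_1$ given by
\[
\mathsf s=(y^2-\mathfrak d)\,\mathsf s_0(y),\qquad\mathfrak d=\ell(1-e^{2\pi iz}).
\]
These divisors are stable because $N\geqslant5$. The loop is immersed in $\cM$ because at least three roots are fixed. Choose $m_1$ with $dV(m_1)=1$ such that, at $z=0$, it changes $\mathfrak d$ at rate $-1$. Adding a multiple of $\partial_zm_0$ supported away from $z=0$, we can arrange \eqref{eq:matching}. Proposition \ref{prop:areal} gives a non-degenerate solution $(\gamma,m)$.

For small $t$, the two roots near the origin are the solutions of $(y-y_0)^2=\mathfrak d$, for smooth functions $y_0$ and $\mathfrak d$ on $\cW$. The other roots remain simple. At $x=0$ we have $d\mathfrak d=-dt-2\pi i\ell\,dz$. After shrinking $I$, the function $\mathfrak d$ vanishes only at $x=0$, and is a local diffeomorphism there. Hence the Higgs field of $U^0_\eps$, which does not depend on $\eps$, vanishes transversally along a smooth surface. Away from the collision, this surface is locally a graph over $\cW$, so $t$ has no critical point. Near the collision it is parametrized by $y'=y-y_0$, and
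\[
t=-\operatorname{Re}(y'^2)+O(|y'|^4).
\]
This is a non-degenerate saddle.

The loop $z\mapsto\mathfrak d(t,z)$ has winding number $0$ about the origin for $t<0$, and $1$ for $t>0$. The two roots thus trace two circles before the collision and a single circle after it.

All these properties persist under $C^2$-small perturbations of the Higgs field. By Theorem \ref{th:main}(2), they hold for $U_\eps$ when $\eps$ is small. By Theorem \ref{th:main}(3), data within $\eps^5$ of those of $U_\eps$ change the solution by $O(\eps^4)$ in $C^2_\eps$, hence by $O(\eps^2)$ in $C^2$. So they hold for these data as well.
\end{proof}

\end{document}
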